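\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}

\title{Symmetry groups, nondegeneracy and exponential multiplicity of sign-changing solutions to a subcritical elliptic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation
\[
\Delta u-u+|u|^{p-1}u=0\quad\text{in }\R^N,\qquad u\in H^1(\R^N),
\]
for every $N\ge2$ and every subcritical $p>1$. We prove that every finite subgroup of $O(N)$ is the exact symmetry group of a solution. The elements of the group that reverse the sign of the solution can be prescribed as well, and the only obstruction is that none of them may be a reflection in a hyperplane. In particular, solutions with no symmetry exist in every dimension. Each admissible symmetry type contains infinitely many non-degenerate solutions, and at least $e^{cE}$ non-congruent solutions of energy at most $E$ when $E$ is large.
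\end{abstract}

\section{Introduction and main results}

This paper is concerned with sign-changing solutions of
\begin{equation}\label{eq}
\Delta u-u+|u|^{p-1}u=0\quad\text{in }\R^N,\qquad u\in H^1(\R^N)\setminus\{0\},
\end{equation}
where $N\ge2$, $p>1$, and $p<\frac{N+2}{N-2}$ if $N\ge3$. The solutions of \eqref{eq} are the real profiles of standing waves for the nonlinear Schr\"odinger and Klein--Gordon equations \cite{BL}. They are critical points of the energy
\[
I(u)=\frac12\int_{\R^N}(|\nabla u|^2+u^2)-\frac1{p+1}\int_{\R^N}|u|^{p+1}.
\]
To describe the large solutions of these evolution equations, one would like to know what the profiles look like, how many there are, and whether they are non-degenerate.

For positive solutions the answer is classical. Up to translation there is only one, denoted by $w$, and it is radial \cite{GNN,K}. The bounded solutions of $\Delta\psi-\psi+pw^{p-1}\psi=0$ are the linear combinations of $\partial_1w,\dots,\partial_Nw$; see \cite{K,CGNT}. For radial solutions with a given number of nodes, Ao, Wei and Yao \cite{AWY} proved uniqueness and non-degeneracy when $p$ is close to the critical exponent. Tang \cite{T} proved uniqueness for all subcritical $p$ when $N\ge3$; see \cite{ZZ} for the plane. Thus the radial solutions form a single sequence up to sign. Each nodal domain carries a definite amount of energy, so only $O(E)$ of them have energy at most $E$.

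Much less is known without radial symmetry. Bartsch and Willem \cite{BW} found nonradial solutions for $N=4$ and $N\ge6$, and Lorca and Ubilla \cite{LU} did so for $N=5$; see \cite{M,JL} for general nonlinearities. These variational constructions impose a continuous group of symmetries. Musso, Pacard and Wei \cite{MPW} glued copies of $\pm w$ to obtain solutions invariant under $D_k\times O(N-2)$, $k\ge7$, and Ao, Musso and Wei \cite{AMW} proved non-degeneracy for solutions of this kind. Ao, Musso, Pacard and Wei \cite{AMPW} constructed solutions with no symmetry for the cubic equation in $\R^2$. Their configurations are planar, and in $\R^N$ such configurations keep the symmetry $O(N-2)$. As far as we know, no solution without symmetry was known for any $N\ge3$, and the possible symmetry groups had not been determined even for $N=2$.

For a solution $u$, let $G_u$ be the group of isometries $g$ of $\R^N$ with $u\circ g=\pm u$, and define $\chi_u:G_u\to\{\pm1\}$ by $u\circ g=\chi_u(g)u$. The group $G_u$ fixes the barycenter of $u^2$, so after a translation it is a closed subgroup of $O(N)$. We call $(G_u,\chi_u)$ the \emph{type} of $u$. Throughout, a \emph{reflection} is a reflection in a hyperplane, which we call its \emph{mirror}. Our first result lists all finite types.

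\begin{thm}\label{thm1}
Let $\Gamma$ be a finite subgroup of $O(N)$ and let $\chi:\Gamma\to\{\pm1\}$ be a homomorphism. Problem \eqref{eq} has a solution of type $(\Gamma,\chi)$ if and only if
\begin{equation}\label{adm}
\chi(\gamma)=1\quad\text{for every reflection }\gamma\in\Gamma.
\end{equation}
\end{thm}

\begin{rk}
The necessity of \eqref{adm} is due to Esteban and Lions \cite{EL}; the point is that there is no other obstruction. The choice $\Gamma=\{1\}$ gives solutions with no symmetry, and $\Gamma=\{\pm1\}$ gives solutions whose only symmetry is $u(-x)=-u(x)$, in every dimension $N\ge2$. In the plane a solution with infinite $G_u$ is radial, so there the list of types is complete. We do not treat infinite groups for $N\ge3$.
\end{rk}

A \emph{Killing field} is a vector field $\xi(x)=Mx+b$ with $M$ skew-symmetric. Our second result says that every admissible type contains solutions which are non-degenerate in the whole space, with no symmetry imposed on the perturbation.

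\begin{thm}\label{thm2}
Assume \eqref{adm}. There are solutions $u$ of type $(\Gamma,\chi)$, with arbitrarily large energy, such that every bounded solution of
\begin{equation}\label{lin}
\Delta\psi-\psi+p|u|^{p-1}\psi=0\quad\text{in }\R^N
\end{equation}
equals $\xi\cdot\nabla u$ for some Killing field $\xi$. This kernel has dimension exactly $N(N+1)/2$.
\end{thm}

Our third result shows that the number of solutions grows at least exponentially with the energy, in contrast with the radial case. We know of no earlier exponential lower bound for \eqref{eq}, in any dimension.

\begin{thm}\label{thm3}
Assume \eqref{adm}. There is $c>0$ such that, for every large $E$, problem \eqref{eq} has at least $e^{cE}$ solutions of type $(\Gamma,\chi)$ with $I(u)\le E$, any two of which satisfy
\begin{equation}\label{sep}
\big\|\,|u|-|u'\circ g|\,\big\|_\infty\ge \tfrac12w(0)\quad\text{for every isometry $g$ of }\R^N.
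\end{equation}
When $N=2$ all these solutions are non-degenerate in the sense of Theorem \ref{thm2}.
\end{thm}

The solutions are made of long chains of copies of $\pm w$, placed along the edges of a network in mechanical equilibrium. This idea is taken from \cite{MPW,AMPW}, and it goes back to Kapouleas' work on surfaces of constant mean curvature \cite{Ka}. The difficulty is to find the network. It must be embedded, all its angles must exceed $\pi/3$, and it must admit a $\chi$-equivariant choice of signs. Moreover, its Hessian is indefinite and must be invertible modulo rigid motions.

We compute the Hessian for only one network, a planar ring modeled on the configuration of \cite{MPW}. We then treat copies of this ring as rigid bodies and join them by edges that carry very small forces. A convexity argument, related to the stress tests of rigidity theory \cite{CW}, shows that these forces can be chosen in equilibrium and with a \emph{definite} second variation. Definiteness survives averaging over $\Gamma$, and this is why all groups and dimensions can be treated at once. Analytic continuation in the spacing of the chains then gives a quantitative form of non-degeneracy. Finally, a chain can contain small rhombi in an arbitrary pattern, which gives the exponential count.

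Section 2 constructs the network. Section 3 carries out a Liapunov--Schmidt reduction with estimates on two derivatives. Theorem \ref{thm1} is proved in Section 4, and Theorems \ref{thm2} and \ref{thm3} in Section 5. Three finite-dimensional lemmas are proved in the appendices.

Except in the proof of necessity, we fix $(\Gamma,\chi)$ satisfying \eqref{adm}. The letters $c,C$ denote positive constants that do not depend on the large parameters $\ell,\kappa$ introduced below. We write $f(u)=|u|^{p-1}u$, and we identify a quadratic form with its symmetric matrix.

\section{The limit problem: balanced networks}

Let $K(r)=r^{1-N/2}K_{N/2-1}(r)$, where $K_\nu$ is the modified Bessel function. Then $(1-\Delta)K(|x|)=c_N\delta_0$ with $c_N>0$. The function $\Psi=-K'=r^{1-N/2}K_{N/2}(r)$ satisfies $\Psi'<0$ and maps $(0,\infty)$ onto itself. Define real-analytic functions $d,\lambda>0$ on $\R$ by
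\[
\Psi(d(z))=e^{-z},\qquad \lambda(z)=d(z)/d'(z).
\]
Thus $d(z)$ is the distance at which the pair potential $K$ produces the force $e^{-z}$.

\begin{lem}\label{lem-d}
For some $R_0$, the function $d$ extends holomorphically to $\{|\arg z|<5\pi/6,\ |z|>R_0\}$, and there
\[
d=z+O(\log|z|),\qquad d'=1+O(|z|^{-1}),\qquad \lambda=d+\tfrac{N-1}2+O(|z|^{-1}).
\]
\end{lem}

\begin{proof}
By Hankel's expansion \cite[\S7.23]{Wa}, $-\log\Psi(r)=r+g(r)$, where $g(r)=\frac{N-1}2\log r+\mathrm{const}+O(|r|^{-1})$ for large $|r|$ with $|\arg r|\le 9\pi/10$. Cauchy's estimates give $g'=\frac{N-1}{2r}+O(|r|^{-2})$ in smaller sectors. Hence $r\mapsto z-g(r)$ is a contraction of the disc $|r-z|\le|z|^{1/2}$. Its fixed point is $d(z)$, and $1/d'=1+g'(d)$.
\end{proof}

A \emph{network} is a finite graph drawn in $\R^N$, with straight edges meeting only at common endpoints, together with a \emph{force} $a_e\ne0$ on each edge $e$. We write $x=(x_v)$ for the positions of the vertices, and $z_e=-\log|a_e|$. The network is \emph{wide} if any two edges at a vertex make an angle greater than $\pi/3$. It is \emph{balanced} if
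\[
\sum_{e=vv'}a_e\frac{x_{v'}-x_v}{|x_{v'}-x_v|}=0\quad\text{for every vertex }v.
\]
Orient the edges arbitrarily. For a family of vectors $h=(h_v)$ and $e=vv'$, put $h_e=h_{v'}-h_v$. Let $h_e^\parallel$ and $h_e^\perp$ be its components parallel and orthogonal to $x_e$, and define
\begin{equation}\label{Q}
Q(h)=\sum_e\frac{a_e}{|x_e|}\Big(|h_e^\perp|^2-\lambda(z_e)|h_e^\parallel|^2\Big).
\end{equation}
This is the Hessian at $x'=x$ of
\begin{equation}\label{V}
V(x')=-\sum_e\operatorname{sgn}(a_e)\,\mu_eK(|x'_e|/\mu_e),\qquad \mu_e=|x_e|/d(z_e),
\end{equation}
and the network is balanced exactly when $\nabla V(x)=0$. In that case $\ker Q$ contains
\[
\cT=\{(\xi(x_v))_v:\ \xi\text{ a Killing field}\}.
\]
A balanced network is \emph{non-degenerate} if $\ker Q=\cT$.

Subdividing an edge $e$ into $e_1,e_2$, both with force $a_e$, preserves non-degeneracy. Indeed, the equation for $h\in\ker Q$ at the new vertex reads $h_{e_1}/|x_{e_1}|=h_{e_2}/|x_{e_2}|$. So $h$ is affine along $e$, and the other equations are unchanged.

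If the network is $\Gamma$-invariant, then $\Gamma$ acts orthogonally on the families $h$ by $(\gamma h)_{\gamma v}=\gamma h_v$. The aim of this section is the following result.

\begin{pop}\label{pop-net}
There is a $\Gamma$-invariant, wide, balanced and non-degenerate network with these properties.
\begin{enumerate}[(i)]
\item Every vertex has degree three, and the vertices affinely span $\R^N$. The group of isometries preserving the union $X$ of the edges is $\Gamma$.
\item There are signs $s(v)=\pm1$ with $s(\gamma v)=\chi(\gamma)s(v)$, and with $s(v)=s(v')$ whenever $a_{vv'}>0$.
\item Some edge $e_*$ with $a_{e_*}<0$ has trivial stabilizer in $\Gamma$.
\end{enumerate}
\end{pop}

We shall use two elementary facts.

\begin{lem}\label{lem-el}
(a) Let $A$ and $B_k\to B$ be quadratic forms on a finite-dimensional space, and let $0\ne t_k\to0$. If the restriction of $B$ to $\ker A$ is non-degenerate, then $A+t_kB_k$ is non-degenerate for large $k$.

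(b) Let $X\subset\R^N$ be compact, with isometry group $\Gamma$. If $\Gamma$-invariant compact sets $X_k$ converge to $X$ in the Hausdorff distance, then the isometry group of $X_k$ is $\Gamma$ for large $k$.
\end{lem}

\begin{proof}
(a) The Schur complement on $\ker A$ is $t_k(B|_{\ker A}+o(1))$.

(b) Choose a neighborhood $\mathcal U=\mathcal U^{-1}$ of the identity in the Euclidean group which contains no nontrivial subgroup and satisfies $\mathcal U^2\cap\gamma\,\mathcal U=\emptyset$ for $\gamma\in\Gamma\setminus\{1\}$. By compactness, the isometry group $G_k$ of $X_k$ lies in $\Gamma\mathcal U$ for large $k$. Then $G_k\cap\mathcal U$ is a subgroup, hence trivial. Since $G_k\supset\Gamma$, we get $G_k=\Gamma$.
\end{proof}

Let $v_j$, $j\in\mathbb Z/48$, be the consecutive vertices of a regular polygon inscribed in a unit circle about the origin. Its side length is $\sigma=2\sin(\pi/48)$. A \emph{wheel} with center $o$ is the polygon with vertices $o+r_1v_j$, together with the segments joining $o$ to these vertices. By the \emph{sides} of a wheel we mean the sides of this polygon.

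For $0<r_2<r_1$ and $t>0$, the associated \emph{ring} is the network consisting of
\begin{itemize}
\item the outer polygon $(o+r_1v_j)$, with force $-t$ on each side;
\item the inner polygon $(o+r_2v_j)$, with force $t$ on each side;
\item the spokes $[o+r_2v_j,o+r_1v_j]$, with force $\sigma t$.
\end{itemize}
A ring is wide. It is balanced because $v_{j+1}+v_{j-1}-2v_j=-\sigma^2v_j$. The next lemma is proved in Appendix A.

\begin{lem}\label{lem-ring}
If $t$ is small, then the ring is a non-degenerate network in $\R^N$ for all $r_1>r_2>0$.
\end{lem}

Consider finitely many disjoint wheels, lying in affine planes $\Pi_i$. A \emph{bar} is a segment that joins interior points of sides of two different wheels, meets the wheels nowhere else, and makes angles greater than $\pi/3$ with the lines of both sides. For a family $\xi=(\xi_i)$ of Killing fields, one for each wheel, put
\[
B_\xi(x,y)=\langle\xi_i(x)-\xi_j(y),x-y\rangle,\qquad x\in\Pi_i,\ y\in\Pi_j.
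\]
By skew-symmetry, $B_\xi$ is affine in $x$ and in $y$ separately. It vanishes when $x=y$.

We call $\xi$ \emph{trivial} if a single Killing field agrees with $\xi_i$ on $\Pi_i$ for every $i$. Let $\cK$ be the space of all families modulo the trivial ones. A segment $b=[x,y]$ defines a linear functional $B_b:\xi\mapsto B_\xi(x,y)$ on $\cK$. The next lemma is proved in Appendix B.

\begin{lem}\label{lem-wheels}
There are a finite $\Gamma$-invariant family of disjoint wheels and a finite family of disjoint bars, freely permuted by $\Gamma$, such that:
\begin{enumerate}[(a)]
\item The stabilizer of each wheel is trivial or is generated by one reflection.
\item Suppose that for each bar $B_\xi$ is constant on $\cL\times\cL'$, where $\cL,\cL'$ are the lines of the sides joined by that bar. Then $\xi$ is trivial.
\item There are affinely independent centers $o_0,\dots,o_N$ with $|o_i-o_j|<|o_i-\gamma o_j|$ for all $0\le i,j\le N$ and all $\gamma\ne1$.
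\end{enumerate}
\end{lem}

The main step is to put forces on the bars.

\begin{lem}\label{lem-stress}
For the wheels of Lemma \ref{lem-wheels}, there are a finite family of disjoint bars $b$, freely permuted by $\Gamma$, and $\Gamma$-invariant numbers $\omega^0_b\ne0$ such that
\begin{equation}\label{stress}
\sum_b\omega^0_bB_b=0,\qquad \sum_b\omega^0_b\frac{B_b^2}{|b|^2}\ \text{ is positive definite on }\cK .
\end{equation}
\end{lem}

\begin{proof}
Put $T(b)=(B_b,|b|^{-2}B_b^2)$. Let $\cS$ be the linear span of the $T(b)$, where $b$ runs over all segments joining the same two sides as some bar of Lemma \ref{lem-wheels}. We claim that $(0,A)\in\cS$ for some positive definite $A$.

If not, the subspace $\{A:(0,A)\in\cS\}$ misses the open convex cone of positive definite forms. By separation, it is annihilated by a functional $A\mapsto\sum_kA(\xi^k)$, with finitely many $\xi^k\in\cK$ not all zero. For $(B,A)\in\cS$, the number $\sum_kA(\xi^k)$ then depends only on $B$, and linearly. So it equals $B(\xi)$ for some fixed $\xi\in\cK$. For each bar this gives the polynomial identity
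\[
\sum_kB_{\xi^k}(x,y)^2=|x-y|^2B_\xi(x,y)\qquad\text{on }\cL\times\cL'.
\]
In each variable the left side has degree at most two, and $|x-y|^2$ has degree exactly two. Hence $B_\xi$ is constant on $\cL\times\cL'$, and $\xi$ is trivial by (b). The right side therefore vanishes, and so does every $B_{\xi^k}$. By (b) again, every $\xi^k$ is trivial. This contradiction proves the claim.

Next we span $\cS$ by disjoint bars. Let $[x,y]$ be a bar of Lemma \ref{lem-wheels}. Orient the directions $\tau,\tau'$ of its two sides so that their projections on $(y-x)^\perp$, which are nonzero, have nonnegative inner product. The map
\[
(t,\vartheta)\mapsto(1-\vartheta)(x+t\tau)+\vartheta(y+t\tau'),\qquad 0\le\vartheta\le1,
\]
is injective and of rank two along $t=0$. Hence it is an embedding for small $|t|$. So there are arbitrarily many disjoint bars arbitrarily close to $[x,y]$.

The map $T$ is real-analytic in the two endpoints. Its values on any open set of segments joining the two sides therefore span the same space as all its values on such segments. We take enough of the disjoint bars and move them slightly, one after another, until their images span this space. We do this for one bar in each orbit and add the $\Gamma$-images. This gives disjoint bars, freely permuted by $\Gamma$, whose images span $\cS$.

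Finally, write $(0,A)=\sum\omega_bT(b)$, average the coefficients over $\Gamma$, and discard the bars with coefficient zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pop-net}]
\emph{Step 1: the underlying graph.} Replace each wheel by a ring, with $t$ as in Lemma \ref{lem-ring}. Take the inner radii very small, and equal for two wheels exactly when these lie in the same orbit. Subdivide the outer sides at the ends of the bars of Lemma \ref{lem-stress}, and add these bars as edges. We obtain an embedded graph $X^0$ with vertices $x^0$. All its degrees equal three and all its angles exceed $\pi/3$.

An isometry $g$ preserving $X^0$ permutes the vertices. Since the inner radii are small, it permutes the inner polygons, and it preserves their sizes. Hence $go_i=\gamma_io_i$ with $\gamma_i\in\Gamma$, for $0\le i\le N$. By Lemma \ref{lem-wheels}(c) all the $\gamma_i$ are equal, so $g\in\Gamma$.

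\emph{Step 2: balancing.} Let $V_0$ be the function \eqref{V} for the union of the subdivided rings, and let $Q_0=D^2V_0(x^0)$. The function $V_0$ is invariant under independent rigid motions of the rings. By Lemma \ref{lem-ring}, $\cN=\ker Q_0$ consists of the displacements given on each ring by a Killing field. We identify $\cK$ with $\cN\cap\cT^\perp$, where $\cT$ is taken at $x^0$.

Represent each $k\in\cN$ by a family $(\xi^k_i)$ of Killing fields, linearly and $\Gamma$-equivariantly in $k$, with $\xi_i^k$ independent of $i$ when $k\in\cT$. Let $k[x]$ be the displacement obtained by evaluating these fields at the positions $x$. Thus $k[x^0]=k$. Put
\[
r(x,\eta,\omega)=\nabla_x\Big(V_0(x)+\frac\eta2\sum_b\omega_b|x_b|^2\Big).
\]
By the implicit function theorem, for $(\eta,\omega)$ near $(0,\omega^0)$ there is a unique $x=x(\eta,\omega)\in x^0+\cN^\perp$ near $x^0$ with $r\in\cN$. It is smooth in $(\eta,\omega)$, it satisfies $x=x^0+O(\eta)$, and it is $\Gamma$-invariant if $\omega$ is. The invariance of $V_0$ gives
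\[
\langle r,k[x]\rangle=\eta\,H(\eta,\omega)(k),\qquad H(\eta,\omega)(k):=\sum_b\omega_b\langle x_b,k[x]_b\rangle .
\]
The functional $H(\eta,\omega)$ vanishes on $\cT$, so we regard it as an element of $\cK^*$.

We have $H(0,\omega)=\sum\omega_bB_b$. By \eqref{stress}, this vanishes at $\omega^0$, and the $B_b$ span $\cK^*$. By averaging, $H(0,\cdot)$ maps the invariant families $\omega$ onto the invariant functionals. The implicit function theorem now gives invariant $\omega(\eta)\to\omega^0$ with $H(\eta,\omega(\eta))=0$. Taking $k=r$ we find $0=\langle r,r[x]\rangle=(1+O(\eta))|r|^2$, so $r=0$.

For small $\eta>0$ we have thus obtained an invariant balanced network with vertices $x$. The force on a bar is $a_b=\eta\omega_b|x_b|$. The force on an edge of a ring is $\pm\Psi(|x_e|/\mu_e)$, with its original sign.

\emph{Step 3: non-degeneracy.} By Lemma \ref{lem-d}, $\lambda(z_b)=(1+o(1))\log\frac1\eta$ on every bar. The rings contribute $D^2V_0(x)=Q_0+O(\eta)$ to \eqref{Q}. Hence
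\[
Q=Q_0-\eta\log\tfrac1\eta\,\big(A+o(1)\big),\qquad A(h)=\sum_b\omega_b^0\frac{\langle h_b,x^0_b\rangle^2}{|x_b^0|^2}.
\]
On $\cT^\perp$ the kernel of $Q_0$ is $\cK$, where $A$ is definite by \eqref{stress}. By Lemma \ref{lem-el}(a), $Q$ is non-degenerate on $\cT^\perp$ for small $\eta$. So $\dim\ker Q\le N(N+1)/2$. Since the vertices affinely span $\R^N$, the network is non-degenerate.

\emph{Step 4: the other properties.} For small $\eta$ the network is embedded and wide, and (i) follows from Step 1 and Lemma \ref{lem-el}(b). For (iii), take an outer edge of the ring centered at $o_0$.

For (ii), delete all edges with negative force; these include all the outer sides. Each remaining component is an inner polygon with its spokes, a bar, or an endpoint of a bar. Its stabilizer is trivial or generated by a reflection, so $\chi=1$ on it by \eqref{adm}. We may therefore set $s=1$ on one component in each orbit and extend by $s(\gamma v)=\chi(\gamma)s(v)$.
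\end{proof}

\section{The Liapunov--Schmidt reduction}

Let $\ell$ be large, let $n\le\exp(\ell^{4/5})$, and fix signs $s_1,\dots,s_n$. We consider configurations $y=(y_1,\dots,y_n)\in(\R^N)^n$ with
\begin{equation}\label{conf}
|y_i-y_j|>\ell-\sqrt\ell\qquad(i\ne j).
\end{equation}
Put $w_j=w(\cdot-y_j)$ and $W=\sum s_jw_j$, and let
\[
\alpha=\min\{p-1,1\},\qquad \varepsilon=e^{-(1+\alpha)\ell/2}.
\]
In this section $a\lesssim b$ means $a\le\exp(C\ell^{4/5})\,b$, uniformly in $n$, $y$ and the signs. We recall that $w\le Ce^{-|x|}$ and $|\nabla w|\le Cw$. Moreover, for some $A_0>0$, the function $w-A_0K$ and its first two derivatives are $O(e^{-(1+\alpha)|x|})$ at infinity. This follows from \cite{GNN} and variation of constants in the radial equation.

Fix a smooth radial $\zeta\ge0$, $\zeta\not\equiv0$, supported in the unit ball. Put $Z=\zeta\nabla w$ and $Z_j=Z(\cdot-y_j)$. The matrix $\int Z\otimes\nabla w$ is a positive multiple of the identity. We look for $u$ and $\mathbf c=(c_j)\in(\R^N)^n$ with
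\begin{equation}\label{proj}
-\Delta u+u-f(u)=\sum_jc_j\cdot Z_j,\qquad \int uZ_j=0\quad(1\le j\le n).
\end{equation}
With $G=(1-\Delta)^{-1}$, this is the equation $\Phi_y(u,\mathbf c)=0$, where
\[
\Phi_y(u,\mathbf c)=\Big(u-G\big[f(u)+\textstyle\sum c_j\cdot Z_j\big],\ \big(\int uZ_j\big)_j\Big).
\]
We work in $C_0(\R^N)\times(\R^N)^n$ with the supremum norms. Note that $G$ is bounded from $L^\infty$ to the space of bounded $C^1$ functions with bounded gradient.

\subsection{The linear problem}

\begin{pop}\label{pop-lin}
For large $\ell$, the operator $D\Phi_y(W,0)$ is invertible, and its inverse is bounded uniformly in $\ell$, $n$ and $y$.
\end{pop}

\begin{proof}
The operator is a compact perturbation of the identity, so an a priori bound is enough. Suppose that along a sequence $\ell\to\infty$ we have $\|\phi\|_\infty+\max|c_j|=1$, while
\[
\phi-G\big[f'(W)\phi+\textstyle\sum c_j\cdot Z_j\big]\to0\ \text{ uniformly},\qquad \max_j\big|\int\phi Z_j\big|\to0 .
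\]
Take any sequence of indices $j$. Along a subsequence, $c_j\to c_\infty$, and $\phi(\cdot+y_j)$ converges locally uniformly to a bounded function $\phi_\infty$ with
\[
(-\Delta+1-f'(w))\phi_\infty=c_\infty\cdot Z,\qquad\int\phi_\infty Z=0.
\]
Testing with $\nabla w$ gives $c_\infty=0$. The non-degeneracy of $w$ then gives $\phi_\infty=0$. Thus $\max|c_j|\to0$, and $\phi\to0$ uniformly on $\bigcup B_R(y_j)$ for each $R$. Outside this set $|W|\le Ce^{-R}+o(1)$. Hence $f'(W)\phi\to0$ uniformly, and so $\phi\to0$ uniformly. This is a contradiction.
\end{proof}

\subsection{The constrained nonlinear problem}

\begin{pop}\label{pop-nl}
For large $\ell$, problem \eqref{proj} has a unique solution $(u_y,\mathbf c(y))$ in a ball of fixed small radius about $(W,0)$. It is of class $C^1$ in $y$, with $u_y$ taking values in $C_0\cap H^1$, and
\begin{gather}
\|u_y-W\|_{C^1}+\|\partial_y(u_y-W)\|_{C^1}+\max|c_j|\lesssim\varepsilon,\label{est}\\
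|u_y(x)|\le C\sum_je^{-|x-y_j|/2}.\label{tail}
\end{gather}
\end{pop}

\begin{proof}
Given $x$, let $y_i$ be a nearest center and $r=|x-y_i|$. Every other center is at distance at least $r'=\max\{r,\ell-\sqrt\ell-r\}$ from $x$. We have $e^{-r'}\lesssim e^{-\ell/2}$ and $e^{-\alpha r-r'}\lesssim\varepsilon$. Hence
\[
\Big|f(W)-\sum s_jf(w_j)\Big|\lesssim e^{-\alpha r-r'}\lesssim\varepsilon .
\]
By parity $\int w_jZ_j=0$, so $|\int WZ_j|\lesssim e^{-\ell}$. Thus $\|\Phi_y(W,0)\|\lesssim\varepsilon$. Since $f'$ is uniformly continuous on bounded sets, Proposition \ref{pop-lin} and the contraction principle give existence, uniqueness and $\|u-W\|_\infty+\max|c_j|\lesssim\varepsilon$. Also $D\Phi_y(u,\mathbf c)$ has a uniformly bounded inverse.

Outside $\bigcup B_R(y_j)$, with $R$ large and fixed, we have $|f(u)|\le|u|/2$. The maximum principle for $-\Delta+\frac12$ gives \eqref{tail}, and so $u\in H^1$. The map $\Phi$ is also $C^1$ when $C_0$ is replaced by $C_0\cap H^1$. On that space its derivative is an injective compact perturbation of the identity. The implicit function theorem gives the $C^1$ dependence on $y$.

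Let a dot denote the derivative in one coordinate of $y_j$. Since $\dot W=G[f'(w_j)\dot W]$, we have
\[
D\Phi_y(u,\mathbf c)(\dot u-\dot W,\dot{\mathbf c})=\Big(G\big[(f'(u)-f'(w_j))\dot W+c_j\cdot\dot Z_j\big],\ \big(-\textstyle\int\dot WZ_k-\delta_{jk}\int u\dot Z_j\big)_k\Big).
\]
The second component is $\lesssim\varepsilon$, because $\int\dot WZ_j+\int s_jw_j\dot Z_j=0$. For the first, it suffices to show that $w_j|f'(u)-f'(w_j)|\lesssim\varepsilon$ at each point $x$.

If $j=i$, we use the inequality $t|f'(t+t')-f'(t)|\le Ct^\alpha|t'|$, valid for bounded $t>0$ and bounded $t'$. It gives the bound $e^{-\alpha r}(e^{-r'}+\varepsilon)\lesssim\varepsilon$. If $j\ne i$, we estimate $f'(u)$ and $f'(w_j)$ separately and get $e^{-r'}(e^{-\alpha r}+\varepsilon^\alpha)\lesssim\varepsilon$.

Therefore $\|\dot u-\dot W\|_\infty+\max|\dot c_k|\lesssim\varepsilon$. It follows that $u-W$ and $\dot u-\dot W$ are images under $G$ of functions that are $\lesssim\varepsilon$. This gives the $C^1$ bounds in \eqref{est}.
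\end{proof}

\subsection{Expansion of the reduced energy}

Put $F(y)=I(u_y)$. By uniqueness, $u_y$ is equivariant under isometries, under relabeling of the centers, and under a change of all the signs. So $F$ is invariant under these operations. To estimate two derivatives of $F$ for every $p>1$, we write $\nabla F$ as a boundary integral. For the use of such local Pohozaev identities in non-degeneracy problems, see \cite{GMPY}.

\begin{pop}\label{pop-F}
The function $F$ is $C^2$. Moreover, $\nabla F(y)=0$ if and only if $\mathbf c(y)=0$, and in that case $u_y$ solves \eqref{eq}. For $k=1,2$,
\begin{equation}\label{expF}
\Big|D^k\Big(F(y)+c_NA_0^2\sum_{i<j}s_is_jK(|y_i-y_j|)\Big)\Big|\lesssim e^{-(1+\alpha/2)\ell}.
\end{equation}
\end{pop}

\begin{proof}
Let $M_j=\int Z_j\otimes\nabla u$. This matrix is invertible by \eqref{est}, and it is $C^1$ in $y$. Differentiating the constraints in a direction $h=(h_j)$ gives
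\begin{equation}\label{dcon}
\int (\partial_hu)Z_j=-M_jh_j.
\end{equation}
Hence, by \eqref{proj},
\begin{equation}\label{gradF}
\nabla_{y_j}F=-M_j^Tc_j.
\end{equation}
This proves the first two assertions.

Let $B=B_{\ell/2}(y_j)$, with outer normal $\nu$. By \eqref{gradF} and the divergence theorem,
\begin{align}
\nabla_{y_j}F&=-\int_B(-\Delta u+u-f(u))\nabla u\notag\\
&=\int_{\partial B}\Big[\partial_\nu u\,\nabla u-\frac12(|\nabla u|^2+u^2)\nu\Big]+\int_{\partial B}\frac{|u|^{p+1}}{p+1}\,\nu .\label{flux}
\end{align}
The identity holds with the same ball for all nearby $y$, so we may keep $B$ fixed when we differentiate it.

Put $v=A_0\sum s_iK(|\cdot-y_i|)$. On $\partial B$, the functions $v$, $\nabla v$ and their first derivatives in $y$ are $\lesssim e^{-\ell/2}$. By \eqref{est}, the same quantities for $u-v$ are $\lesssim\varepsilon$. So in \eqref{flux} we may replace $u$ by $v$ and drop the last integral. The error and its first derivatives in $y$ are $\lesssim\varepsilon e^{-\ell/2}=e^{-(1+\alpha/2)\ell}$.

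Write $v=v_1+v_2$ with $v_1=A_0s_jK(|\cdot-y_j|)$. The terms quadratic in $v_1$ integrate to zero by symmetry. Those quadratic in $v_2$ integrate to zero because $(1-\Delta)v_2=0$ in $B$. Since $(1-\Delta)v_1=c_NA_0s_j\delta_{y_j}$, the mixed terms give $-c_NA_0s_j\nabla v_2(y_j)$. This proves \eqref{expF}.
\end{proof}

\section{The existence result}

From now on we fix the network of Proposition \ref{pop-net}, with its data $x,a_e,z_e,\cT,X,e_*$. We shall enlarge it by a large factor $\kappa$ and replace each edge by a chain of signed points. Certain pairs of points will be called \emph{bonds}, and we put
\begin{equation}\label{U}
U(y)=-\sum_{\text{bonds }ij}s_is_jK(|y_i-y_j|).
\end{equation}
The following consequence of the contraction principle will be used twice.

\begin{lem}\label{lem-N}
Let $J$ be $C^2$ on a closed Euclidean ball of radius $r$ about $y_0$, and let $H$ be a matrix with $\|H^{-1}\|\le M$. Suppose that $\|D^2J-H\|\le1/(2M)$ on the ball and $|\nabla J(y_0)|\le r/(4M)$. Then $J$ has exactly one critical point in the ball. It lies within $r/2$ of $y_0$, and $\|(D^2J)^{-1}\|\le2M$ there.
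\end{lem}

\subsection{Links and the choice of the spacing}

A chain is made of \emph{links}. A link with parameter $z$ and unit direction $\be$ has ends $A$ and $B=A+l(z)\be$. There are two kinds.

A \emph{simple link} is the single bond $AB$, with $l=d$. Its force is $a=s_As_Be^{-z}$.

A \emph{rhombus} depends also on a unit vector $\theta\perp\be$. It has two more points, $P^\pm=\frac12(A+B)\pm d_1\sin\varphi\ \theta$, and five bonds: $AP^\pm$, $BP^\pm$ and $P^+P^-$. The points $A,B$ have one sign and $P^\pm$ have the other. Its length is $l=\rho(z):=2d_1\cos\varphi$, where
\begin{equation}\label{rh}
d_1=d\big(z+\log(2\cos\varphi)\big),\qquad 2d_1\sin\varphi=d(z-\log\tan\varphi).
\end{equation}
So the four sides repel with force $e^{-z}/(2\cos\varphi)$, and the diagonal attracts with force $e^{-z}\tan\varphi$. We define the force of the rhombus to be $a=-e^{-z}$.

For both kinds, the gradient of the energy \eqref{U} of the link is $a\be$ at $B$ and $-a\be$ at $A$. For a rhombus it vanishes at $P^\pm$. The Hessian of a simple link is $\langle S(h_B-h_A),h_B-h_A\rangle$, where
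\begin{equation}\label{S}
S^{-1}=a^{-1}\big(l(z)\,\pi^\perp-l'(z)\,\pi^\parallel\big)
\end{equation}
and $\pi^\parallel,\pi^\perp$ are the projections on $\R\be$ and $\be^\perp$. The next lemma, proved in Appendix C, says that a rhombus behaves in the same way.

\begin{lem}\label{lem-rh}
For $|\arg z|<4\pi/5$ and $|z|$ large, \eqref{rh} has a holomorphic solution, real for real $z$, with
\[
\varphi=\pi/6+O(|z|^{-1}),\qquad\rho=\sqrt3\,z+O(\log|z|),\qquad\rho'=\sqrt3+o(1).
\]
For large real $z$, restrict the Hessian of a rhombus to displacements with $h_{P^+}-h_{P^-}\in\operatorname{span}\{\be,\theta\}$. Then the block of the variables $h_{P^\pm}$ has an inverse of norm $O(ze^z)$. Its Schur complement is $\langle S(h_B-h_A),h_B-h_A\rangle$, with $S$ given by \eqref{S} for $l=\rho$.
\end{lem}

Let $\beta\ge0$. Put $\beta_e=\beta$ on the orbit of $e_*$ and $\beta_e=0$ on the other edges. This will be the ratio of rhombi to simple links on $e$. Define
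\[
l_e(z)=d(z+z_e)+\beta_e\rho(z+z_e),\qquad Q_z(h)=\sum_e\frac{a_e}{|x_e|}\Big(|h_e^\perp|^2-\frac{l_e(z)}{l_e'(z)}|h_e^\parallel|^2\Big).
\]
For $\beta=0$ and $z=0$ this is the form \eqref{Q}. We need to invert it for large $z$.

\begin{lem}\label{lem-ell}
Let $\beta\ge0$ be small enough. For every large $\kappa$ there is $\ell$ with
\begin{equation}\label{kl}
\ell^{3/4}\le\log\kappa\le3\ell^{3/4}
\end{equation}
such that the restriction of $Q_\ell$ to $\cT^\perp$ has an inverse of norm at most $\kappa^{o(1)}$.
\end{lem}

\begin{proof}
Let $D_\beta(z)$ be the determinant of $Q_z$ on $\cT^\perp$. By Lemmas \ref{lem-d} and \ref{lem-rh}, there is $R$ such that for $0\le\beta\le1$ the entries of $Q_z$ are holomorphic and $O(|z|)$ in the sector $|\arg(z-R)|<3\pi/4$. The function $D_0$ is real-analytic on $\R$, and $D_0(0)\ne0$. So $D_0(z_0)\ne0$ for some real $z_0>R$, and then $D_\beta(z_0)\ne0$ for all small $\beta$.

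For suitable $c$ and $m$, the function $g(t)=c(1+t)^{-m}D_\beta(R+t^{3/2})$ is holomorphic with $|g|\le1$ in $\operatorname{Re}t>0$. It does not vanish at $t_0=(z_0-R)^{2/3}$. Let $\varpi$ be the harmonic measure of $[1,2]$ in the half-plane slit along $[1,2]$. By Hopf's lemma, $\varpi(t)\ge ct$ for small $t>0$. The maximum principle for $\log|g|$ gives, for large $T$,
\[
\log|g(t_0)|\le\varpi(t_0/T)\,\log\max_{[T,2T]}|g|.
\]
Hence $\max_{[T,2T]}|g|\ge e^{-CT}$. Since $2^{3/2}<3$, every interval $[L,3L]$ with $L$ large contains some $\ell$ with $|D_\beta(\ell)|\ge\exp(-C\ell^{2/3})$. Taking $(3L)^{3/4}=\log\kappa$ gives \eqref{kl}. By Cramer's rule the inverse has norm at most $\exp(C\ell^{2/3})=\kappa^{o(1)}$.
\end{proof}

Fix such a $\beta$, let $\kappa\to\infty$, and take $\ell$ from the lemma. Note that $\ell=\kappa^{o(1)}$, and that $\kappa^Ce^{-c\ell}\to0$ for all $c,C>0$.

\subsection{Critical points of the model energy}

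Choose $\Gamma$-invariant integers
\[
m_e=\frac{\kappa|x_e|}{l_e(\ell)}+O(1),\qquad q_e=\lfloor\beta_em_e\rfloor,
\]
with $(-1)^{m_e}=s(v)s(v')$ whenever $e=vv'$ and $a_e<0$. A chain of $m_e$ simple links and $q_e$ rhombi, all with parameter $z+z_e$, has length $\kappa\Lambda_e(z)$, where
\[
\Lambda_e(z)=\frac{m_ed(z+z_e)+q_e\rho(z+z_e)}{\kappa}=|x_e|\frac{l_e(z)}{l_e(\ell)}+O(\ell/\kappa)\quad\text{in }C^2([\ell-1,\ell+1]).
\]
In particular $\Lambda_e'\ge c/\ell$. For $x'$ near $x$ define
\[
J(x')=\sum_eJ_e(|x'_e|),\qquad J_e'(L)=a_e\exp\big(\ell-\Lambda_e^{-1}(L)\big).
\]
Since the network is balanced, $\nabla J(x)=O(\ell^C/\kappa)$. Also $D^2J(x)=Q_\ell+O(\ell^C/\kappa)$, and $D^3J=O(\ell^C)$ within distance $\kappa^{-1/2}$ of $x$.

We apply Lemma \ref{lem-N} on $x+\cT^\perp$ with $r=\kappa^{-1/2}$. It gives a critical point $\tilde x$, which is $\Gamma$-invariant by uniqueness, and
\begin{equation}\label{Jinv}
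\big\|\big(D^2J(\tilde x)|_{\cT^\perp}\big)^{-1}\big\|\le\kappa^{o(1)}.
\end{equation}
The function $J$ is invariant under rigid motions, and the Killing fields evaluated at $\tilde x$ form a complement of $\cT^\perp$. So $\nabla J(\tilde x)=0$. Put $\ell_e=\Lambda_e^{-1}(|\tilde x_e|)$ and $\tilde a_e=a_ee^{\ell-\ell_e}$.

We now place a point with sign $s(v)$ at each $\kappa\tilde x_v$. Along each edge $e$ we put $m_e$ simple links and $q_e$ rhombi, with parameter $\ell_e+z_e$ and force $e^{-\ell}\tilde a_e$. The signs are constant along $e$ if $a_e>0$, and they change across each simple link if $a_e<0$. This is consistent at both ends, by Proposition \ref{pop-net}(ii) and the parity of $m_e$.

On $e_*$ we reserve $q=q_{e_*}$ consecutive pairs of links at a fixed place in the middle third of the edge. There is room for them because $\beta$ is small. Each pair consists of one rhombus and one simple link, in either order, and all other links are simple. We call each of the $2^q$ choices a \emph{word}. We fix a word and copy it to the edges $\gamma e_*$. Then $\Gamma$ permutes the labels $j$ of the points, with $s_{\gamma j}=\chi(\gamma)s_j$, and it permutes the rhombi freely.

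The vectors $\theta$ of all the rhombi together range over a product $\Theta$ of spheres $S^{N-2}$, which is a point if $\beta=0$. For $\theta\in\Theta$ denote the resulting configuration by $y^0(\theta)$. All estimates below are uniform in $\theta$ and in the word.

The number $n$ of points satisfies $c\kappa/\ell\le n\le C\kappa/\ell$. Every bond has length $\ell+O(\log\ell)$, and there is $\delta_0>0$ such that
\begin{equation}\label{far}
|y_i^0-y_j^0|\ge(1+\delta_0)\ell\quad\text{if $i\ne j$ and $ij$ is not a bond.}
\end{equation}
Within one chain, such distances are at least $(\sqrt3-o(1))\ell$. For two chains leaving a vertex at an angle $\vartheta>\pi/3$, they are at least $(2\sin\frac\vartheta2-o(1))\ell$. Disjoint chains are at distance at least $c\kappa$, and so is a rhombus from every other chain. This proves \eqref{far}.

The forces of consecutive links cancel, and the forces at the vertices cancel because $\nabla J(\tilde x)=0$. Hence $\nabla U(y^0(\theta))=0$.

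Let $Y_\theta$ be the space of displacements $h=(h_j)$ whose components at the vertices form an element of $\cT^\perp$, and for which $h_{P^+}-h_{P^-}\in\operatorname{span}\{\be,\theta\}$ in each rhombus.

\begin{lem}\label{lem-inv}
The restriction of $e^\ell D^2U(y^0(\theta))$ to $Y_\theta$ has an inverse of norm at most $\kappa^C$.
\end{lem}

\begin{proof}
Let $h\in Y_\theta$ have an image of norm at most one under this restricted Hessian. We must show that $|h|\le\kappa^C$. By Lemma \ref{lem-rh} we can eliminate the variables $h_{P^\pm}$, at the price of right-hand sides of size $O(\kappa^C)$.

Along an edge $e$, let $h_0,h_1,\dots$ be the displacements of the successive ends of the links. Put $g_k=e^\ell S_k(h_k-h_{k-1})$, where $S_k$ is the matrix \eqref{S} of the $k$th link. The equations at the junctions say that $g_{k+1}-g_k=O(\kappa^C)$. So $g_k=g_1+O(\kappa^C)$ for all $k$, and
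\[
h_e=\sum_ke^{-\ell}S_k^{-1}g_k=\frac\kappa{\tilde a_e}\big(\Lambda_e(\ell_e)\pi^\perp-\Lambda_e'(\ell_e)\pi^\parallel\big)g_1+O(\kappa^C).
\]
The matrix on the right is $\kappa H_e^{-1}$, where $H_e$ is the Hessian of $J_e(|\cdot|)$ at $\tilde x_e$. Thus $g_k=\kappa^{-1}H_eh_e+O(\kappa^C)$.

The equations at the vertices now say that the projection of $D^2J(\tilde x)(h_v)_v$ on $\cT^\perp$ is $O(\kappa^C)$. By \eqref{Jinv}, $h_v=O(\kappa^C)$ at every vertex. This bounds in turn the $g_k$, the $h_k$ and the $h_{P^\pm}$.
\end{proof}

\subsection{Critical points of the reduced energy}

\begin{pop}\label{pop-crit}
For large $\kappa$ and every word, $F$ has a $\Gamma$-invariant critical point $y$ such that, for some $\theta\in\Theta$, we have $|y-y^0(\theta)|=o(1)$ and $D^2F(y)$ is non-degenerate on $Y_\theta$.
\end{pop}

\begin{proof}
By \eqref{kl}, Section 3 applies on the unit ball about $y^0(\theta)$. By \eqref{expF} and \eqref{far} there is $\delta>0$ such that on this ball
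\[
|D^k(F-c_NA_0^2U)|\le e^{-(1+\delta)\ell}\quad(k=1,2),\qquad e^\ell|D^3U|\le\kappa^C.
\]
By Lemma \ref{lem-inv}, we can apply Lemma \ref{lem-N} to $e^\ell F$ on $y^0(\theta)+Y_\theta$, with $M=\kappa^C$ and $r=e^{-\delta\ell/2}$. We get a non-degenerate critical point $y(\theta)$ of this restriction. By uniqueness and the implicit function theorem, $y(\theta)$ is $C^1$ and $\Gamma$-equivariant in $\theta$.

Since $\Gamma$ permutes the rhombi freely, its fixed points in $\Theta$ form a nonempty compact submanifold. Let $\theta$ maximize $F(y(\theta))$ on this submanifold. At a fixed point, the gradient of an invariant function is tangent to the fixed set. So $\theta$ is a critical point on all of $\Theta$. The configuration $y=y(\theta)$ is invariant, and $\nabla F(y)$ is orthogonal to $Y_\theta$ and to the range of $\partial_\theta y$.

In each rhombus, $y_{P^+}-y_{P^-}$ is a combination of $\be$ and $\theta$ in which the coefficient of $\theta$ is not zero. Hence $Y_\theta$ and the range of $\partial_\theta y$ together span all displacements whose vertex components lie in $\cT^\perp$. The infinitesimal rigid motions form a complement of this space, and $F$ is invariant under rigid motions. Therefore $\nabla F(y)=0$.
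\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first recall the argument of \cite{EL} for necessity. Suppose that a solution $u$ is odd in $x_1$. Multiplying \eqref{eq} by $\partial_1u$ and integrating over $\{x_1>0\}$ gives $\nabla u=0$ on $\{x_1=0\}$. By unique continuation $u\equiv0$, which is excluded.

Now assume \eqref{adm}, and let $y$ be given by Proposition \ref{pop-crit}. By Proposition \ref{pop-F}, $u=u_y$ solves \eqref{eq}. We have $W\circ\gamma=\chi(\gamma)W$ for $\gamma\in\Gamma$, so the uniqueness in Proposition \ref{pop-nl} gives $u\circ\gamma=\chi(\gamma)u$.

By \eqref{est}, the compact $\Gamma$-invariant set $\kappa^{-1}\{|u|\ge w(0)/2\}$ converges to $X$ as $\kappa\to\infty$, uniformly in the word. By Lemma \ref{lem-el}(b), its isometry group is $\Gamma$ for large $\kappa$. Every element of $G_u$ preserves $\{|u|\ge w(0)/2\}$, so $G_u=\Gamma$. Thus $u$ has type $(\Gamma,\chi)$.
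\end{proof}

\section{The non-degeneracy and multiplicity results}

Let $u=u_y$ be one of the solutions just constructed. We have $I(u)=(\frac12-\frac1{p+1})\int|u|^{p+1}$. By \eqref{est}, $u$ is uniformly bounded and close to $\pm w_j$ near each center. By \eqref{tail}, $\int|u|\le Cn$. Therefore
\begin{equation}\label{en}
c\,\kappa/\ell\le I(u)\le C\kappa/\ell .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $\beta=0$ or $N=2$. Then the rhombi impose no condition in the definition of $Y_\theta$, so $Y_\theta$ has codimension $N(N+1)/2$. By Proposition \ref{pop-crit},
\[
\dim\ker D^2F(y)\le N(N+1)/2.
\]
Let $\psi$ be a bounded solution of \eqref{lin}. Then $\psi=G[f'(u)\psi]$, and so $\psi\in C_0(\R^N)$. By \eqref{dcon} there is $h$ with $\int(\psi-\partial_hu)Z_j=0$ for all $j$. Since $\mathbf c(y)=0$, differentiation of \eqref{proj} gives
\[
D\Phi_y(u,0)(\psi-\partial_hu,-\partial_h\mathbf c)=0.
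\]
This operator is invertible, so $\psi=\partial_hu$ and $\partial_h\mathbf c=0$. By \eqref{gradF}, $h\in\ker D^2F(y)$. Hence the bounded solutions of \eqref{lin} form a space of dimension at most $N(N+1)/2$.

For each Killing field $\xi$, the function $\xi\cdot\nabla u$ solves \eqref{lin}. It is bounded because $\nabla u$ decays exponentially. If it vanishes identically, then the flow of $\xi$ lies in the finite group $G_u$, so $\xi=0$. These functions therefore form a space of dimension $N(N+1)/2$, which is the whole kernel. By \eqref{en}, $I(u)\to\infty$ as $\kappa\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix a small $\beta>0$. For each large $\kappa$ we have $2^q$ solutions of type $(\Gamma,\chi)$, one for each word. By \eqref{kl} and \eqref{en},
\[
q\ge c_1\kappa(\log\kappa)^{-4/3},\qquad I(u)\le C_1\kappa(\log\kappa)^{-4/3}.
\]
Given a large $E$, choose $\kappa$ so that the last bound equals $E$. Then $2^q\ge e^{cE}$. Non-degeneracy for $N=2$ was shown in the previous proof, so it remains to prove \eqref{sep}.

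Suppose that \eqref{sep} fails along a sequence $\kappa\to\infty$, for solutions $u,u'$ with different words and for isometries $g$. By \eqref{est}, $g$ maps each center of $u$ to within $O(1)$ of a center of $u'$, and $g^{-1}$ has the converse property. This defines a bijection between the two sets of centers. By \eqref{far}, it preserves bonds in both directions.

Along a subsequence, the isometries $\kappa^{-1}g(\kappa\,\cdot)$ converge to an isometry preserving $X$, that is, to some $\gamma\in\Gamma$. Since $|u'|$ is $\Gamma$-invariant, we may replace $g$ by $\gamma^{-1}g$. Then the bijection moves each center by $o(\kappa)$.

The center at a vertex $v$ is the only center with three bonds within distance $c\kappa$ of $\kappa x_v$. So the bijection respects the vertices. It therefore maps the chain of $u$ along $e_*$ onto the chain of $u'$ along $e_*$, by a graph isomorphism that respects both ends. Such an isomorphism preserves the order of the rhombi and the simple links. Thus the two words are equal, which is a contradiction.
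\end{proof}

\section{Appendices}

\subsection{Appendix A}

We prove Lemma \ref{lem-ring}. Put $\lambda_1=\lambda(-\log t)$ and $\lambda_2=\lambda(-\log(\sigma t))$. By Lemma \ref{lem-d}, as $t\to0$,
\begin{equation}\label{A1}
\lambda_1\to\infty,\qquad\lambda_2-\lambda_1\to\log(1/\sigma)\ne0.
\end{equation}
For $h=(h_j)_{j\in\mathbb Z/48}$ let $\delta_j=\sigma^{-1}\langle h_{j+1}-h_j,v_{j+1}-v_j\rangle$, and define
\[
P(h)=\sum_j\big(|h_{j+1}-h_j|^2-(\lambda_1+1)\delta_j^2\big),\qquad S(h)=\sum_j\big(|h_j|^2-(\lambda_2+1)\langle h_j,v_j\rangle^2\big).
\]
If $h^1,h^2$ are the displacements of the outer and inner polygons, then
\[
t^{-1}Q=-\frac{P(h^1)}{\sigma r_1}+\frac{P(h^2)}{\sigma r_2}+\frac{\sigma}{r_1-r_2}S(h^1-h^2).
\]
An element of $\ker Q$ therefore satisfies
\[
\frac{Ph^1}{r_1}=\frac{Ph^2}{r_2}=\frac{\sigma^2}{r_1-r_2}S(h^1-h^2),
\]
where $P,S$ now denote the matrices. It follows that $r_2h^1-r_1h^2\in\ker P$ and $h^1-h^2\in\ker(P-\sigma^2S)$. Since $r_1\ne r_2$,
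\begin{equation}\label{A2}
\dim\ker Q\le\dim\ker P+\dim\ker(P-\sigma^2S).
\end{equation}

On $\{\sum h_j=0\}$ the form $\sum|h_{j+1}-h_j|^2$ is positive definite. By Lemma \ref{lem-el}(a), $P$ is non-degenerate on this subspace for small $t$. So $\dim\ker P\le N$.

In $P-\sigma^2S$, the $N-2$ components normal to the plane of the ring decouple. Each contributes the scalar form $\sum(h_{j+1}-h_j)^2-\sigma^2\sum h_j^2$. Its kernel consists of the Fourier modes $\pm1$ and has dimension two.

In the plane, write $h_j=\alpha_jv_j+\beta_jv_j^\perp$, where $v_j^\perp$ is the positively oriented unit tangent to the circle. Then
\[
\delta_j=\tfrac\sigma2(\alpha_j+\alpha_{j+1})+\cos\tfrac\pi{48}\,(\beta_{j+1}-\beta_j),
\]
and $P-\sigma^2S=-\lambda_1A+B$ with
\begin{align*}
A&=\sum\delta_j^2-\sigma^2\sum\alpha_j^2,\\
B&=\sum\big(|h_{j+1}-h_j|^2-\delta_j^2\big)-\sigma^2\sum\beta_j^2+(\lambda_2-\lambda_1)\sigma^2\sum\alpha_j^2 .
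\end{align*}
We compute $\ker A$ on the hyperplane $\sum\beta_j=0$. Variation of the $\beta_j$ shows that $\delta_j$ is a constant $\delta$. Variation of $\alpha_j$ gives $\alpha_j=\delta/\sigma$, and then all $\beta_j$ vanish. So the kernel is spanned by the dilation $h_j=v_j$, on which $B=48\sigma^2(\lambda_2-\lambda_1)$. By \eqref{A1} and Lemma \ref{lem-el}(a), $-\lambda_1A+B$ is non-degenerate on the hyperplane for small $t$. Its kernel thus has dimension at most one.

By \eqref{A2}, $\dim\ker Q\le N+2(N-2)+1=3N-3$. This is the dimension of the space of restrictions of Killing fields to a plane. Hence $\ker Q=\cT$. \qed

\subsection{Appendix B}

We prove Lemma \ref{lem-wheels}. The centers and the planes are chosen first, and the wheels are then taken small. They are placed at one center in each orbit and transported by $\Gamma$. If a center lies on a mirror, the plane of its wheel will contain the normal to the mirror, and two opposite vertices will lie on the mirror. Such a wheel is invariant under the reflection.

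\medskip\noindent\emph{The case $N=2$.} Take as centers a finite $\Gamma$-invariant subset of the unit circle with gaps shorter than $\pi/6$. Let it contain all the points of the circle that lie on mirrors, and three very close points off the mirrors. Then (a) and (c) hold. The group acts freely on the pairs of consecutive centers, since an element exchanging two of them would be a reflection whose mirror passes between them.

Take one such pair $o,o'$ in each orbit. Choose a side of each of the two wheels so that the two sides are not parallel, and their outer normals make angles at most $\pi/8$ with $o'-o$ and $o-o'$ respectively. Join the midpoints of these sides, and add the $\Gamma$-images. For small wheels these segments are disjoint bars.

Let $\xi$ be as in (b), and consider a bar between wheels $i$ and $j$. The lines $\cL,\cL'$ meet, so the constant value of $B_\xi$ is zero. Thus $\langle(\xi_i-\xi_j)(x),x-y\rangle=0$ for $x\in\cL$ and $y\in\cL'$. It follows that $\xi_i-\xi_j$ vanishes on $\cL\setminus\cL'$, and hence everywhere. So $\xi$ is trivial.

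\medskip\noindent\emph{The case $N\ge3$. Step 1: the centers.} Call an open convex set $O$ a \emph{cell} if $\gamma O\cap O=\emptyset$ for all $\gamma\ne1$. Outside finitely many subspaces of codimension at least two, each point is of one of two kinds. A \emph{free} point has trivial stabilizer, and small balls about it are cells. A \emph{mirror} point has a stabilizer generated by one reflection, and the mirror cuts small balls about it into two cells.

Join a free point to each of its images by a polygonal path that avoids those subspaces and meets the mirrors in finitely many points. Subdivide the paths finely and add their images. This gives a finite connected $\Gamma$-invariant graph, whose edges are allowed to cross. Two adjacent nodes either lie in a common cell, or one is a mirror point and the other lies in a half-ball cell centered at it.

Replace each node, equivariantly, by a \emph{cluster} of $N+1$ distinct nonzero centers very close to it. The centers of a free cluster are affinely independent. Those of a mirror cluster lie in the mirror and affinely span it. Then (a) holds, and (c) holds for any free cluster.

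Call two centers \emph{neighbors} if they lie in the same free cluster or in adjacent clusters. Neighbors belong to different orbits, and at least one of them is free. We choose the plane $\Pi_o$ of each center $o$ to contain $o$ \emph{and the origin}, in such a way that
\begin{equation}\label{B1}
o'\notin\Pi_o\quad\text{whenever $o'$ is a neighbor of }o.
\end{equation}
To do this, first fix the mirror centers, whose planes are then determined. Next choose the free centers, one orbit at a time, off these planes and off the lines through the origin and the previous centers. Finally choose the planes of the free centers generically.

\medskip\noindent\emph{Step 2: the bars.} Let $o,o'$ be neighbors and $\be=(o'-o)/|o'-o|$. By \eqref{B1}, $\be$ lies in neither plane. The sides of a wheel have $24$ equally spaced directions, and at least five of them satisfy $|\langle\tau,\be\rangle|\le\sin\frac\pi8<\frac12$.

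Choose two such directions $\tau_1,\tau_2$ for the first wheel. Each plane $\operatorname{span}\{\tau_i,\be\}$ meets $\Pi_{o'}$ in at most a line. So we can choose two such directions $\tau_1',\tau_2'$ for the second wheel with $\tau_i,\tau_j',\be$ linearly independent for all $i,j$. For each of these directions choose a side having it. If one of the wheels is centered on a mirror, choose its sides in the half-space that contains the other wheel.

If the wheels are small, each of the four resulting pairs of sides is skew. Moreover, every segment joining interior points of such a pair lies in a cell and satisfies the angle condition. These segments, without their endpoints, smoothly foliate the interior of a tetrahedron. So almost every one of them meets the wheels only at its endpoints and misses any given finite set of bars. We choose one and add its $\Gamma$-images, which are disjoint because it lies in a cell. We repeat this for all four pairs of sides and for all pairs of neighbors.

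\medskip\noindent\emph{Step 3: property (b).} Let $\xi$ be as in (b), and let $o,o'$ be neighbors. In each of the two planes, the two chosen lines meet and affinely span the plane. Since $B_\xi$ is affine in each variable, it is constant on $\Pi_o\times\Pi_{o'}$. Both planes contain the origin, so the constant is zero.

Let $o_0,\dots,o_N$ be a free cluster, and let $\xi^*$ be the affine vector field with $\xi^*(o_i)=\xi_{o_i}(o_i)$. The quadratic form of its linear part vanishes on every $o_i-o_j$, so $\xi^*$ is a Killing field. Let $o$ belong to this cluster or to an adjacent one, and let $y\in\Pi_o$. For all $i$,
\[
\langle\xi_o(y)-\xi^*(y),y-o_i\rangle=\langle\xi_o(y)-\xi_{o_i}(o_i),y-o_i\rangle=0.
\]
The vectors $y-o_i$ span $\R^N$, so $\xi_o=\xi^*$ on $\Pi_o$.

Every cluster affinely spans at least a hyperplane, and a Killing field is determined by its values on a hyperplane. The graph is connected and no two mirror nodes are adjacent. Hence $\xi^*$ is the same for all free clusters, and $\xi$ is trivial. \qed

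\subsection{Appendix C}

We prove Lemma \ref{lem-rh}. System \eqref{rh} reduces to
\[
2\sin\varphi=\frac{d(z-\log\tan\varphi)}{d(z+\log(2\cos\varphi))}.
\]
By Lemma \ref{lem-d}, the right side is $1+O(|z|^{-1})$. This holds uniformly for $\varphi$ in a small complex disc about $\pi/6$, and for large $z$ in a sector slightly wider than $|\arg z|<4\pi/5$. Rouch\'e's theorem gives a unique and simple root $\varphi(z)=\pi/6+O(|z|^{-1})$. It is holomorphic in $z$, and real for real $z$. The expansion of $\rho$ follows, and Cauchy's estimates give that of $\rho'$.

Now let $z$ be real, and write
\[
k=\tfrac12(h_B-h_A),\qquad h_{P^\pm}=\tfrac12(h_A+h_B)+m\pm g,\qquad g\in\operatorname{span}\{\be,\theta\}.
\]
We use the subscripts $1$ and $2$ for the components of $k,m,g$ along $\be$ and $\theta$. The ratio of force to length is $a/\rho$ on the four sides and $-a/\rho$ on the diagonal. Let $\Lambda$ and $\Lambda_0$ be the values of $\lambda+1$ on the sides and on the diagonal. Both are $(1+o(1))z$.

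The two sides of direction $\cos\varphi\,\be+\sin\varphi\,\theta$ have relative displacements $k+g\pm m$. The other two have $k-g\pm m$, and the diagonal has $2g$. Adding the five terms, we find that the Hessian is $4a/\rho$ times
\begin{align*}
&|m|^2-\Lambda\big(m_1^2\cos^2\varphi+m_2^2\sin^2\varphi\big)+|k|^2+\Lambda_0g_2^2\\
&\qquad-\Lambda(k_1\cos\varphi+g_2\sin\varphi)^2-\Lambda(g_1\cos\varphi+k_2\sin\varphi)^2 .
\end{align*}
The block of the variables $(m,g)$ is diagonal. Its entries are
\[
1-\Lambda\cos^2\varphi,\qquad1-\Lambda\sin^2\varphi,\qquad-\Lambda\cos^2\varphi,\qquad\Lambda_0-\Lambda\sin^2\varphi,
\]
together with $N-2$ entries equal to $1$. For large $z$ they all have modulus at least one. This gives the bound $O(ze^z)$ for the inverse.

Eliminating $m$ and $g$ leaves $(4a/\rho)(|\pi^\perp k|^2-\lambda_*k_1^2)$ for some number $\lambda_*$. To find $\lambda_*$, differentiate the rhombus with respect to $z$. The points $P^\pm$ stay in equilibrium, the vector $B-A$ has derivative $\rho'\be$, and the force $a\be$ has derivative $-a\be$. Hence $-(a/\rho)\lambda_*\rho'=-a$, that is, $\lambda_*=\rho/\rho'$. This is \eqref{S} with $l=\rho$. \qed

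\end{document}
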